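\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\E{{\mathcal E}}
\def\id{{\rm id}}
\def\dist{\mathop{\rm dist}}
\newcommand\Lie[1]{{\mathfrak{#1}}}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}

\begin{document}
\title[Sobolev contact maps on Carnot groups]{Sobolev contact maps on Carnot groups and the critical exponent in Pansu's rigidity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ottazzi and Warhurst raised the question whether a Carnot group which is rigid for smooth contact maps can be nonrigid for contact homeomorphisms in the horizontal Sobolev class $HW^{1,1}_{loc}$. We show that this always happens. In dimension at least $4$, every diffeomorphism between two Carnot groups is a limit of homeomorphisms which, together with their inverses, are contact maps of class $HW^{1,p}_{loc}$ for all $p<2$. We then find the exact exponent at which rigidity appears on the quaternionic Heisenberg group of dimension $4n+3$: its $HW^{1,p}_{loc}$ contact homeomorphisms are all M\"obius transformations if and only if $p\geq n+1$.
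\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a Carnot group, that is, a simply connected nilpotent Lie group whose Lie algebra carries a stratification $\Lie{n}=\Lie{g}_{-s}\oplus\cdots\oplus\Lie{g}_{-1}$ and an inner product. We identify $N$ with $\R^m$ through exponential coordinates. An orthonormal basis $\{e_i\}$ of $\Lie{g}_{-1}$ gives left invariant vector fields $X_i$, which span the {\it horizontal bundle} $\mathcal H$. We write $d_N$ for the Carnot--Carath\'eodory distance, $\delta_t$ for the dilations and $Q$ for the homogeneous dimension.

A function belongs to $HW^{1,p}_{loc}$ if it lies in $L^p_{loc}$ together with its distributional derivatives along the $X_i$. A homeomorphism $f$ between open subsets of Carnot groups is an {\it $HW^{1,p}$ contact map} if its coordinates are in $HW^{1,p}_{loc}$ and the vectors $X_if(x)$ are horizontal at $f(x)$ for almost every $x$. Quasiconformal maps are of this kind, with $p>Q$. The group $N$ is {\it rigid} in a given class if the contact maps of that class form a finite dimensional family.

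Ottazzi and Warhurst \cite{OW} proved that $N$ is rigid in the class $C^2$ exactly when the complexification of $\Lie{g}_{-1}$ contains no nonzero $X$ with ${\rm rank}\,{\rm ad}X\leq1$. Lelmi \cite{Lel} lowered the regularity to $C^1$. As a motivation for their work, Ottazzi and Warhurst pointed out that they knew of no group which is rigid for smooth maps and nonrigid in $HW^{1,1}_{loc}$, and they traced the issue to remarks of Kor\'anyi, Heinonen and Tyson. Our first result says that every rigid group is such an example.

\begin{theorem}\label{main1}
Let $N$ and $N'$ be Carnot groups of the same dimension $m\geq4$, let $h:N\to N'$ be a diffeomorphism and let $Z\subset N$ be finite. Then $h$ is a locally uniform limit of homeomorphisms $f:N\to N'$ such that $f=h$ on $Z$ and both $f$ and $f^{-1}$ are $HW^{1,p}$ contact maps for every $p<2$.
\end{theorem}

No contact condition is imposed on $h$. The images of any number of points can therefore be prescribed, and these maps do not lie in a finite dimensional family. Groups of dimension at most $3$ are already nonrigid for smooth maps, so {\it no Carnot group is rigid in $HW^{1,p}_{loc}$ when $p<2$}. Moreover, in dimension at least $4$ contact equivalence in this class remembers only the dimension, whereas quasiconformally equivalent Carnot groups are isomorphic \cite{Pansu}.

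The question then becomes at which exponent rigidity sets in. The model case is the quaternionic Heisenberg group, whose one point compactification is the boundary of quaternionic hyperbolic space. Pansu \cite{Pansu} proved that the quasiconformal homeomorphisms of this boundary are {\it M\"obius transformations}, that is, they come from $Sp(n+1,1)$; see \cite{CapCow} for the local statement. We obtain the sharp Sobolev form of this theorem.

\begin{theorem}\label{main2}
Let $N$ be the quaternionic Heisenberg group of dimension $4n+3$, where $n\geq1$.
\begin{itemize}
\item[(i)] Every $HW^{1,n+1}$ contact map between connected open subsets of $N$ is the restriction of a M\"obius transformation.
\item[(ii)] Theorem~\ref{main1} holds for $N'=N$ with $p<n+1$ in place of $p<2$.
\end{itemize}
Thus $N$ is rigid in $HW^{1,p}_{loc}$ if and only if $p\geq n+1$.
\end{theorem}

In (i) there is no bound on the distortion, and the differential is not assumed to be invertible anywhere. The critical exponent is about one quarter of $Q=4n+6$. The case $n=1$ shows that the exponent $2$ in Theorem~\ref{main1} cannot be improved, and letting $n$ grow we see that no finite exponent gives rigidity for all rigid groups. We do not determine the critical exponent of other rigid groups.

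We now recall the closest earlier work. Kleiner, M\"uller and Xie \cite{KMX1,KMX2} proved rigidity theorems for Sobolev maps whose differential is almost everywhere invertible, notably on products and on complexified groups, and drew attention to the role of the exponent. They also conjectured that quasiconformal maps of rigid groups are smooth. Theorem~\ref{main1} does not bear on that conjecture, because our maps have zero Jacobian almost everywhere when $N'$ is nonabelian. Euclidean Sobolev homeomorphisms with zero Jacobian, or with gradient of low rank, were built in \cite{Hencl,DHS,FMO}; there no constraint links the gradient to the value of the map. Sobolev surjections onto Carnot groups appear in \cite{HT}, and Sobolev extensions into Lipschitz connected spaces in \cite{Zim}. The difficulty here is to have the contact condition and injectivity at once. We keep track of a diffeomorphism and of two discontinuous horizontal maps, which approximate it and its inverse, and we improve the approximation alternately in the source and in the target.

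For Theorem~\ref{main2}(i) we push forward horizontal currents, in the spirit of \cite{KMX1}. Injectivity gives the large minors of the differential much more integrability than is assumed, and this lets us reach currents of dimension $2n$. In that dimension every horizontal cycle is harmonic. The use of the middle dimension to obtain a linear equation is modelled on the sharp Liouville theorem of Iwaniec and Martin \cite{IM}.

Section~\ref{prelim} collects known facts and proves a Lipschitz extension property. In Section~\ref{proof1} we prove a statement which contains both Theorem~\ref{main1} and Theorem~\ref{main2}(ii). Section~\ref{Liouville} is devoted to Theorem~\ref{main2}(i).

\section{Preliminaries}\label{prelim}

\subsection{Sobolev contact maps}\label{sob}

On bounded subsets of a Carnot group of step $s$ we have
\begin{equation}\label{ballbox}
C^{-1}|x-y|\leq d_N(x,y)\leq C|x-y|^{1/s},
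\end{equation}
where $|\cdot|$ is the Euclidean norm.

Let $f:\U\to\V$ be an $HW^{1,1}$ contact map between open subsets of $N$. Its {\it horizontal differential} $A(x):\Lie{g}_{-1}\to\Lie{g}_{-1}$ sends $e_i$ to the first layer component of $X_if(x)$. We use the approximate Pansu differentiability of Sobolev maps and the area formula \cite{Vod,Mag} in the following form. For almost every $x$, the map $A(x)$ extends to a strata preserving endomorphism $df(x)$ of $\Lie{n}$. Up to a null set, $\U$ is a countable disjoint union of compact sets $K$ on which $f$ is Lipschitz, and
\begin{equation}\label{area}
\int_K(\psi\circ f)\,|\det df|\,dx=\int_{f(K)}\psi\,dy
\end{equation}
for all Borel functions $\psi\geq0$. Since $f$ is a homeomorphism, it follows that $\det df\in L^1_{loc}(\U)$.

\subsection{The quaternionic Heisenberg group}\label{quat}

Let $J_1,J_2,J_3$ be the left multiplications by the three imaginary units on $\HH^n=\R^{4n}$, and put $\omega_a(v,w)=\langle J_av,w\rangle$. The quaternionic Heisenberg algebra has $\Lie{g}_{-1}=\HH^n$ and $\Lie{g}_{-2}={\rm span}\{Y_1,Y_2,Y_3\}$, with $[v,w]=\sum_a\omega_a(v,w)Y_a$. We write points of the group as $(q,z)$ and set $\|(q,z)\|=(|q|^4+16|z|^2)^{1/4}$. We need three classical facts.
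\begin{itemize}
\item[(a)] A M\"obius transformation is a real analytic contact diffeomorphism away from at most one point. Every smooth contact diffeomorphism between connected open sets is the restriction of one \cite{Yam,CDKR}.
\item[(b)] There is a M\"obius transformation $\sigma$, the inversion, such that $\|\sigma(x)\|=\|x\|^{-1}$ and the horizontal differential of $\sigma$ at $x$ is $\|x\|^{-2}$ times an isometry \cite{CDKRi}.
\item[(c)] The operator $\sum X_i^2$ has the fundamental solution $c\|x\|^{2-Q}$, and the distributions which it annihilates are real analytic \cite{Kap}.
\end{itemize}
The invertible case of the next lemma is due to Pansu \cite{Pansu}.

\begin{lemma}\label{dichotomy}
Suppose that $A:\HH^n\to\HH^n$ extends to a strata preserving endomorphism of the Lie algebra. Then either ${\rm rank}\,A\leq n$, or $A$ is $\lambda$ times an isometry for some $\lambda>0$. In the second case the determinant of the endomorphism is $\pm\lambda^Q$.
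\end{lemma}

\begin{proof}
The hypothesis says that each $K_a=A^{tr}J_aA$ is a linear combination of $J_1,J_2,J_3$. If all the $K_a$ vanish, then the image $W$ of $A$ and the spaces $J_1W,J_2W,J_3W$ are mutually orthogonal, so $\dim W\leq n$. Otherwise some $K_a$ is invertible, and hence so is $A$. Then $A^{tr}A=-K_2K_1^{-1}K_3$ is a symmetric element of the algebra spanned by $I,J_1,J_2,J_3$, so it is a scalar $\lambda^2$. The $\lambda^{-2}K_a$ are orthogonal conjugates of the $J_a$, whence the induced map on $\Lie{g}_{-2}$ is $\lambda^2$ times an isometry.
\end{proof}

\subsection{Lipschitz connectivity}\label{conn}

A Carnot group is {\it Lipschitz $(k-1)$-connected} if there is a constant $C$ such that, for $1\leq j\leq k$, every $\ell$-Lipschitz map $\partial[0,1]^j\to(N,d_N)$ has a $C\ell$-Lipschitz extension to $[0,1]^j$. For $k=1$ this always holds, because $d_N$ is geodesic.

In this subsection $N$ has step $2$. Following Gromov \cite{Gro}, we call an abelian subspace $\Lie{a}\subset\Lie{g}_{-1}$ {\it regular} if $y\mapsto[y,\cdot]|_{\Lie{a}}$ maps $\Lie{g}_{-1}$ onto ${\rm Hom}(\Lie{a},\Lie{g}_{-2})$. The subspace $\R^n\subset\HH^n$ is abelian and regular, since $\omega_a(J_by,x)=-\delta_{ab}\langle y,x\rangle$ for $x,y\in\R^n$.

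\begin{lemma}\label{lipconn}
If $\Lie{g}_{-1}$ contains a regular abelian subspace $\Lie{a}$ of dimension $k$, then $N$ is Lipschitz $(k-1)$-connected.
\end{lemma}

Statements of this type go back to \cite{Gro}, and the case of jet groups is proved in \cite{WY}. We give a direct proof, in which an idea of G\"unther \cite{Gun} replaces the Nash implicit function theorem.

Write $\Lie{g}_{-1}=\Lie{a}\oplus\Lie{b}$ and give $\exp(x+y+z)$ the coordinates $(x,y,t)$, where $x\in\Lie{a}$, $y\in\Lie{b}$, $z\in\Lie{g}_{-2}$ and $t=z-\frac12[x,y]$. Then
\begin{equation}\label{law}
(x_0,y_0,t_0)(x,y,t)=\big(x_0+x,\ y_0+y,\ t_0+t+[y_0,x]+\tfrac12[y_0,y]\big).
\end{equation}
A {\it sheet} over an open subset of $\Lie{a}$ is a horizontal graph $x\mapsto(x,y(x),t(x))$ of Sobolev class $H^{k+1}_{loc}\subset C^1$. Horizontality means that
\begin{equation}\label{sheet}
dt-[y,dx]-\tfrac12[y,dy]=0.
\end{equation}
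By the norm of a sheet we mean the $H^{k+1}$ norm of $(y,t)$. We denote by $B_r$ the open $r$-neighbourhood of a set $B$.

\begin{lemma}\label{cutoff}
Given $r,R>0$ there are $\epsilon_0,C>0$ with the following property. If $B\subset\Lie{a}$ is a compact subset of the ball of radius $R$, then every sheet over $B_r$ of norm $\epsilon\leq\epsilon_0$ agrees over $B_{r/4}$ with a sheet over $\Lie{a}$ of norm at most $C\epsilon$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(B_r)$ equal to $1$ on $B_{r/2}$. Choose a bounded smooth open set $D$ which contains the closure of $\{\chi\neq0,1\}$ and whose closure misses $B_{r/4}$. One choice can be made to serve for all sets close to $B$ in the Hausdorff metric, so finitely many pairs $(\chi,D)$ suffice and the constants below are uniform.

By \cite[Theorem 4.6]{CM}, applied to the components of $D$, there are linear operators $\mathsf T$ and $\mathsf L$ on forms supported in $\bar D$ such that
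$$a=d\mathsf Ta+\mathsf Tda+\mathsf La.$$
Both preserve this support condition and are bounded from $H^k$ to $H^{k+1}$. For a $\Lie{b}$-valued $b\in H^{k+1}$ supported in $\bar D$, put $y'=\chi y+b$ and
$$a(b)=d(\chi t)-[\chi y,dx]-\tfrac12[y',dy'].$$
By \eqref{sheet} this $1$-form is supported in $\bar D$. Its exterior derivative involves only first derivatives of $\chi y$ and $b$, and $H^k(\Lie{a})$ is an algebra. Hence $b\mapsto(a(b),da(b))\in H^k$ has size $O(\epsilon+\|b\|^2)$ and local Lipschitz constant $O(\epsilon+\|b\|)$.

Since $\Lie{a}$ is regular, the map $b\mapsto[b,dx]$ has a pointwise linear right inverse. For small $\epsilon$, the contraction principle therefore gives a $b$ with $\|b\|\leq C\epsilon$ and
$$[b,dx]=\mathsf Tda(b)+\mathsf La(b).$$
The pair $(y',\chi t-\mathsf Ta(b))$ satisfies \eqref{sheet} and is the required sheet.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lipconn}]
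Let $I=[0,1]^j$ with $j\leq k$, and let $F:\partial I\to N$ be Lipschitz. After a dilation we may take $F$ to be $1$-Lipschitz. Fix a Whitney triangulation of the interior of $I$: it has bounded valence, its simplices have finitely many shapes, and their diameters are comparable to their distances from $\partial I$. For a vertex $v$ let $r_v=\dist(v,\partial I)$, and let $g_v$ be the value of $F$ at a point nearest to $v$. Then $d_N(g_v,g_w)\leq Cr_v$ for adjacent vertices $v,w$.

Enumerate the vertices and choose in turn $\xi_v\in\Lie{a}$, with $|\xi_v|\leq r_v$, at distance at least $cr_v$ from the affine span of any $k$ or fewer of the points $\xi_w$ already attached to neighbours of $v$. This is possible with a uniform $c>0$, since only boundedly many proper affine subspaces must be avoided. Let $L$ be a large constant. Let $\lambda$ be the map into $\Lie{a}$ which is affine on simplices and satisfies $\lambda(v)=x(g_v)+L\xi_v$.

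To each vertex attach the chart $\nu_v(g)=\delta_{1/(Lr_v)}(g_v^{-1}g)$. It takes sheets to sheets and induces a similarity of $\Lie{a}$. For large $L$, if $v$ is a vertex of a simplex $\sigma$, then in this chart $\lambda(\sigma)$ is a uniformly nondegenerate simplex in a fixed ball. For adjacent vertices, $\nu_v\nu_w^{-1}$ is a dilation by a factor comparable to $1$, followed by a left translation of size $O(1/L)$. Call a sheet {\it flat} at $v$ if in the chart $\nu_v$ it has norm $O(1/L)$ over each fixed ball. By \eqref{law}, a sheet which is flat at $v$ is flat at the neighbours of $v$.

By induction on $i=\dim\sigma$ we attach to each simplex $\sigma$ a sheet $\Gamma_\sigma$ over $\Lie{a}$, flat at the vertices of $\sigma$, with the following property. For every face $\tau$ of $\sigma$, we have $\Gamma_\sigma=\Gamma_\tau$ on the $c_i$-neighbourhood of $\lambda(\tau)$, measured in the chart of any vertex of $\sigma$. The constants $c_0\geq c_1\geq\dots>0$ will not depend on $L$. For a vertex, take $\Gamma_v=g_v\exp\Lie{a}$.

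Suppose $i\geq1$, and let $r$ be small. If a point is within $r$ of both $\lambda(\tau)$ and $\lambda(\tau')$, where $\tau,\tau'$ are proper faces of $\sigma$, then by nondegeneracy $\tau\cap\tau'\neq\emptyset$ and the point is within $Cr$ of $\lambda(\tau\cap\tau')$. If $Cr<c_{i-1}$, both $\Gamma_\tau$ and $\Gamma_{\tau'}$ agree with $\Gamma_{\tau\cap\tau'}$ there. So the sheets of the proper faces define a single sheet, of norm $O(1/L)$, over the $r$-neighbourhood of $\lambda(\partial\sigma)$. For $L$ large, Lemma~\ref{cutoff} provides $\Gamma_\sigma$. There are at most $k$ stages, so one value of $L$, depending only on $N$, works throughout.

Now define $F=\Gamma_\sigma\circ\lambda$ on each $\sigma$. These definitions agree on common faces. On $\sigma$ the map is $C^1$ and horizontal, with derivative at most $CL$, and its image lies within $CLr_v$ of $g_v$. It therefore attains the given boundary values continuously and is $CL$-Lipschitz on $I$.
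\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{proof1}

We prove the following more precise statement.

\begin{theorem}\label{flex}
Let $k\geq1$, and let $N,N'$ be Lipschitz $(k-1)$-connected Carnot groups of the same dimension $m\geq2k+2$. Let $h:N\to N'$ be a diffeomorphism and let $Z\subset N$ be finite. Then $h$ is a locally uniform limit of homeomorphisms $f:N\to N'$, equal to $h$ on $Z$, such that $f$ and $f^{-1}$ belong to the Euclidean space $W^{1,p}_{loc}$ for every $p<k+1$ and all their partial derivatives are horizontal almost everywhere.
\end{theorem}

Such $f$ and $f^{-1}$ are $HW^{1,p}$ contact maps, because the $X_i$ are smooth combinations of partial derivatives. Theorem~\ref{main1} is the case $k=1$. By Lemma~\ref{lipconn}, Theorem~\ref{main2}(ii) follows on taking $k=n$.

Throughout this section $k$, $m$, $N$ and $N'$ are as in Theorem~\ref{flex}, $1\leq p<k+1$, and $\Omega\subset\R^m$ is an open cube. Sums and differences of maps are Euclidean. We denote by $\W$ the class of bounded maps on $\Omega$ which lie in $W^{1,q}(\Omega)$ for all $q<k+1$. Pointwise statements about such maps are understood off a null set. For $w\in\W$ put
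$$[w]=\int_{\Omega\cap\{w\neq0\}}(1+|Dw|^p)\,dx,$$
and note that $[w+w']\leq2^p([w]+[w'])$.

\subsection{Polyhedral maps}

A {\it $k$-complex} is a finite union of closed faces, of dimension at most $k$, of a dyadic cubical grid in some $\R^M$. We call $F:\Omega\to N$ {\it polyhedral} if $F=\Phi\circ\rho$, where $\rho\in\W$ takes values in a $k$-complex $K$ and $\Phi:K\to(N,d_N)$ is Lipschitz. Such a map is in $\W$, though it may be discontinuous. It is $d_N$-absolutely continuous on almost every coordinate line, so its partial derivatives are horizontal almost everywhere. Everything in this subsection applies equally to $N'$.

The first lemma is the Federer--Fleming projection, with the averaging argument of Hardt and Lin \cite{HL}.

\begin{lemma}\label{FF}
Let $\rho\in\W$ take values in $\R^M$, let $E\subset\Omega$ be measurable, and fix a cubical grid in $\R^M$. There is $\rho'\in\W$, with values in the $k$-skeleton, such that $\rho'(x)$ lies in every closed face containing $\rho(x)$, $\rho'(x)=\rho(x)$ whenever $\rho(x)$ is in the $k$-skeleton, and
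$$\int_E|D\rho'|^p\leq C(M,k,p)\int_E|D\rho|^p.$$
\end{lemma}

\begin{proof}
We may assume that $M>k$ and that the grid is $\Z^M$. Write the coordinates of $y\in\R^M$ as $y_i=c_i+v_i$, with $c_i\in\frac12+\Z$ and $|v_i|\leq\frac12$, and let $\mu(y)$ be the $(k+1)$-th smallest of the numbers $|v_i|$. The formula
$$\Pi(y)_i=c_i+\frac{v_i}{2\max(|v_i|,\mu(y))}$$
defines a retraction of $\{\mu>0\}$ onto the $k$-skeleton. It preserves closed faces and has local Lipschitz constant at most $C/\mu$.

For $a\in(\frac14,\frac34)^M$, let $\beta_a$ be the coordinatewise piecewise linear homeomorphism which fixes the integers and sends $a_i+\ell$ to $\frac12+\ell$ for $\ell\in\Z$. Put $\rho_a=\beta_a^{-1}\Pi\beta_a\rho$. For $q<k+1$, the integral of $\mu(\beta_ay)^{-q}$ with respect to $a$ is bounded independently of $y$. Also, a given rectifiable curve misses $\{\mu\circ\beta_a=0\}$ for almost every $a$, since $k+1\geq2$. By Fubini's theorem, for almost every $a$ the map $\rho_a$ is absolutely continuous on almost all coordinate lines and lies in $\W$, and the required inequality holds on average over $a$.
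\end{proof}

The next lemma turns Euclidean perturbations into polyhedral ones.

\begin{lemma}\label{absorb}
Let $F$ be polyhedral and let $R,\epsilon>0$. For every $\R^m$-valued $w\in\W$ with $|w|\leq R$ there is a polyhedral map $F_w$ such that $F_w=F$ on $\{w=0\}$ and $|F_w-F-w|\leq\epsilon$. These maps can be chosen so that $F_w\to F$ in $W^{1,p}(\Omega)$ as $[w]\to0$.
\end{lemma}

\begin{proof}
Write $F=\Phi\circ\rho$ and take $R$ to be an integer. Let $K'$ be the $k$-skeleton of $K\times[-R,R]^m$ in a dyadic grid of small side $\eta$. It contains $K\times\{0\}$. Set $\Phi'(q,y)=\Phi(q)+y$ on $K\times\{0\}$ and at all vertices of $K'$. Extend $\Phi'$ over the remaining faces, in order of increasing dimension, by Lipschitz connectivity. By \eqref{ballbox}, $\Phi'$ has Lipschitz constant $O(\eta^{1/s-1})$ on each face. Hence $|\Phi'(q,y)-\Phi(q)-y|=O(\eta^{1/s})$ on $K'$.

Apply Lemma~\ref{FF} to $(\rho,w)$ with $E=\{w\neq0\}$, and put $F_w=\Phi'\circ\rho'$. The first two assertions hold once $\eta$ is small. Neither $\eta$ nor $\Phi'$ depends on $w$, so
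$$\int_E|DF_w|^p\leq C\int_E\big(|D\rho|^p+|Dw|^p\big)$$
with $C$ independent of $w$. The right side and the measure of $E$ tend to $0$ with $[w]$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{separate}
Let $F$ be polyhedral and let $B,B'\subset\bar\Omega$ be disjoint compact sets. Then $F$ can be approximated, uniformly and in $W^{1,p}(\Omega)$ at the same time, by polyhedral maps $F'$ for which $F'(B\cap\Omega)$ and $F'(B'\cap\Omega)$ are at positive distance.
\end{lemma}

\begin{proof}
Write $F=\Phi\circ\rho$ and $P=\Phi(K)$. Let $\chi=(1-\dist(\cdot,B)/t)_+$. For small $t$ this function vanishes on $B'$, and $E=\Omega\cap\{0<\chi<1\}$ has small measure. The set $PP^{-1}$, formed with the group law, is a Lipschitz image of $K\times K$. It is null because $2k<m$. Hence for each small dyadic $\eta$ we can choose $\tau\in N$, with $|\tau|\leq\eta$, such that $\tau P\cap P=\emptyset$ and $d_N(\tau y,y)\leq\eta$ for $y\in P$.

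Let $K'$ be the $k$-skeleton of $K\times[0,\eta]$ in the grid of side $\eta$. Set $\Phi'=\Phi$ on $K\times\{0\}$ and $\Phi'=\tau\Phi$ on $K\times\{\eta\}$, and extend as before. This time the Lipschitz constants on the faces are bounded independently of $\eta$. Apply Lemma~\ref{FF} to $(\rho,\eta\chi)$ and put $F'=\Phi'\circ\rho'$. Then $|F'-F|\leq C\eta$. Moreover $F'=F$ where $\chi=0$ and $F'=\tau F$ where $\chi=1$, which gives the separation. Finally
$$\int_E|DF'|^p\leq C\int_E\big(|D\rho|^p+(\eta/t)^p\big),$$
so it suffices to take first $t$ and then $\eta$ small.
\end{proof}

\subsection{Moving thin sets}

Call a compact subset of $\R^m$ {\it thin} if it is contained in a Euclidean Lipschitz image of a $k$-complex. We adapt the shearing trick of Klee \cite{Klee} to move thin sets at a small cost in energy.

\begin{lemma}\label{shear}
Let $P$ be thin, and let $\zeta:P\to\R^m$ be continuous with $|\zeta-\id|\leq\delta$. For every $\epsilon>0$ there is a diffeomorphism $\kappa$ of $\R^m$ such that $|\kappa-\id|\leq m\delta$ on $\R^m$, $|\kappa-\zeta|\leq\epsilon$ on $P$, and $[\kappa-\id]\leq\epsilon$.
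\end{lemma}

\begin{proof}
Let $a_1,\dots,a_m$ be the coordinates of $\zeta-\id$. Starting with $\kappa_0=\id$, suppose that $\kappa_{i-1}$ has been constructed. The set $P_i=\kappa_{i-1}(P)$ is thin. Its secant directions are null in the unit sphere, since $2k<m-1$. So there is a unit vector $v$, as close as we wish to the $i$-th coordinate vector, such that the orthogonal projection $\pi$ onto $v^\perp$ is injective on $P_i$. Consequently there is a smooth function $b$ on $v^\perp$, with $|b|\leq\delta$, such that $b\circ\pi\circ\kappa_{i-1}$ is as close as we wish to $a_i$ on $P$.

Let $0\leq\chi\leq1$ be a smooth function on $v^\perp$ which equals $1$ on $\pi P_i$, is supported in the $t$-neighbourhood of that set, and satisfies $|D\chi|\leq C/t$. Let $\kappa_i$ be $\kappa_{i-1}$ followed by the diffeomorphism $y\mapsto y+(\chi b)(\pi y)v$. The support of $\chi$ has measure $O(t^{m-1-k})$, so
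$$[\kappa_i-\kappa_{i-1}]=O(t^{m-1-k-p}).$$
This tends to $0$ with $t$, because $m-1-k\geq k+1>p$. Take $\kappa=\kappa_m$.
\end{proof}

\subsection{The iteration}

Let $h:N\to N'$ be a diffeomorphism, and let $F:\Omega\to N'$ and $G:\Omega\to N$ be polyhedral. We say that $(h,F,G)$ is {\it $\delta$-accurate} on $\Omega$ if
$$|h^{-1}\circ F-\id|\leq\delta\qquad\text{and}\qquad|G-h^{-1}|\leq\delta\qquad\text{on }\Omega.$$
Both errors are measured in $N$. The main step trades them for arbitrarily small errors measured in $N'$.

\begin{lemma}\label{step}
Let $(h,F,G)$ be $\delta$-accurate on $\Omega$. Let $\tilde\Omega\supset\Omega$ be an open cube, let $Z\subset N$ be finite and let $\epsilon>0$. There are polyhedral maps $\tilde F,\tilde G$ on $\tilde\Omega$ and a diffeomorphism $\phi$ of $N$ such that
\begin{itemize}
\item[(i)] $\phi$ fixes $Z$ pointwise and $|\phi-\id|\leq C_m\delta$, where $C_m$ depends only on $m$;
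\item[(ii)] $\tilde F$ and $\tilde G$ are within $\epsilon$ of $F$ and $G$ in $W^{1,p}(\Omega)$;
\item[(iii)] $((h\circ\phi)^{-1},\tilde G,\tilde F)$ is $\epsilon$-accurate on $\tilde\Omega$, that is,
$$|h\circ\phi\circ\tilde G-\id|\leq\epsilon\qquad\text{and}\qquad|\tilde F-h\circ\phi|\leq\epsilon.$$
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\epsilon$ is small, and in particular that $\epsilon\leq\delta$. All points at which $h$ is evaluated below lie in a ball which does not depend on $\epsilon$. It is therefore enough to obtain (iii) up to a factor depending on the Lipschitz constant of $h$ on that ball.

{\it Enlarging the cube.} Put $u=h^{-1}\circ F$. Extend $F$ and $u-\id$ to $\tilde\Omega$ by repeated reflection in the faces of $\Omega$. The extension of $F$ is polyhedral, and $w=h\circ u-F$ vanishes on $\Omega$. Lemma~\ref{absorb} gives a polyhedral map which equals $F$ on $\Omega$ and is uniformly as close as we wish to $h\circ u$. We treat $G$ in the same way, reflecting $G$ and $G-h^{-1}$. So we may assume that $\Omega=\tilde\Omega$ and that the triple is $2\delta$-accurate. We again write $u=h^{-1}\circ F$.

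{\it The map $\tilde G$.} Cover $\bar\Omega$ by finitely many small closed cubes, on each of which $h^{-1}$ varies by at most $\epsilon/2$. Apply Lemma~\ref{separate} to each disjoint pair of these cubes in turn, with perturbations small enough to keep the gaps already obtained. We get a polyhedral map $\tilde G$ which satisfies (ii) and $|\tilde G-h^{-1}|\leq3\delta$, and a number $\gamma\in(0,\delta)$ such that
$$|\tilde G(y)-\tilde G(y')|<\gamma\quad\Longrightarrow\quad|h^{-1}(y)-h^{-1}(y')|\leq\epsilon.$$
The closure $P$ of $\tilde G(\Omega)$ is thin. By including a small generic left translation among the perturbations, we also arrange that $P\cap Z=\emptyset$.

Take a finite partition of unity $\{\chi_i\}$ on $P$ subordinate to balls of radius $\gamma$ with centres $\tilde G(y_i)$. Set $\zeta=\sum_i\chi_ih^{-1}(y_i)$ on $P$ and $\zeta=\id$ on $Z$. Then
\begin{equation}\label{zeta}
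|\zeta\circ\tilde G-h^{-1}|\leq\epsilon\quad\text{on }\Omega,\qquad|\zeta-\id|\leq4\delta\quad\text{on }P\cup Z.
\end{equation}

{\it The diffeomorphism $\phi$.} We claim that there are a diffeomorphism $\phi$ and a map $w\in\W$, with $[w]$ arbitrarily small, such that $|\phi-\id|$ and $|w|$ are at most $C_m\delta$ and
\begin{equation}\label{claim}
|u+w-\phi|\leq6\epsilon\quad\text{on }\Omega,\qquad|\phi-\zeta|\leq\epsilon\quad\text{on }P\cup Z.
\end{equation}
Let $\Theta(y)=(1-3\epsilon/|y|)_+\,y$. This map is $1$-Lipschitz, vanishes for $|y|\leq3\epsilon$, and satisfies $|\Theta(y)-y|\leq3\epsilon$.

First, reflect and mollify $u-\id$. This gives a smooth map $v$ of $\R^m$ with $|v-\id|\leq2\delta$, so close to $u$ in $W^{1,p}(\Omega)$ that $[\Theta(v-u)]$ is as small as we wish.

Second, choose $r\leq\delta$ so that $v$ varies by at most $\epsilon$ on each cube of the grid $r\Z^m$ which meets $\bar\Omega$. Let $P_0$ be the union of the $k$-faces of these cubes. Lemma~\ref{shear} gives a diffeomorphism $\kappa'$ with $|\kappa'-\id|\leq2m\delta$, and with $|\kappa'-v|\leq\epsilon$ on $P_0$. For small $t$, choose a diffeomorphism of $\R$ which fixes $r\Z$, has derivative $O(1/t)$, and sends every point at distance at least $t$ from $r(\frac12+\Z)$ to within $t$ of $r\Z$. Let $\Sigma_t$ act by this diffeomorphism on each coordinate, and put $\psi=\kappa'\circ\Sigma_t$. The map $\Sigma_t$ preserves each cube of the grid, so $|\psi-\id|\leq3m\delta$.

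Let $E_t$ be the set of points of $\Omega$ having at least $k+1$ coordinates within $t$ of $r(\frac12+\Z)$. Its measure is $O(t^{k+1})$. If $x\in\Omega\setminus E_t$, then $\Sigma_t(x)$ is within $\sqrt m\,t$ of $P_0$, and hence $|\psi(x)-v(x)|\leq3\epsilon$ once $t$ is small. Therefore
$$[\Theta(\psi-v)]=O(t^{k+1-p}),$$
and we fix $t$ so that this is as small as we wish.

Third, apply Lemma~\ref{shear} to $\psi^{-1}\circ\zeta$ on $P\cup Z$, and put $\phi=\psi\circ\kappa$. By \eqref{zeta} we have $|\phi-\id|\leq C_m\delta$. Since $\psi$ is now fixed, we can arrange that $|\phi-\zeta|\leq\epsilon$ on $P\cup Z$ and that $[\phi-\psi]\leq C_\psi[\kappa-\id]$ is as small as we wish. The claim follows with
$$w=\Theta(v-u)+\Theta(\psi-v)+(\phi-\psi).$$

{\it The map $\tilde F$.} The maps $w'=h\circ(u+w)-F$ are uniformly bounded, and
$$[w']\leq C[w]+C\int_{\{w\neq0\}}|Du|^p,$$
which tends to $0$ with $[w]$. If $[w]$ is small enough, Lemma~\ref{absorb} thus gives a polyhedral map $\tilde F$ which satisfies (ii) and $|\tilde F-h\circ(u+w)|\leq\epsilon$. By \eqref{zeta} and \eqref{claim}, both errors in (iii) are $O(\epsilon)$.

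Finally, $\phi$ moves each point of $Z$ by at most $\epsilon$. We follow it by a diffeomorphism, supported in the disjoint balls of radius $2\epsilon$ about these points, which returns them to their places. This gives (i) and changes the errors by $O(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flex}]
Fix $\eta>0$, an exhaustion of $\R^m$ by cubes $\Omega_1\subset\Omega_2\subset\cdots$, and exponents $p_j\uparrow k+1$. Put $h_1=h$ and $\delta_1=\eta$. Lemma~\ref{absorb}, applied to constant maps, gives polyhedral maps $F_1,G_1$ such that $(h_1^{-1},G_1,F_1)$ is $\delta_1$-accurate on $\Omega_1$.

We now apply Lemma~\ref{step} repeatedly, exchanging each time the roles of $(N,Z)$ and $(N',h(Z))$. At the $j$-th application we take $p=p_j$, $\tilde\Omega=\Omega_{j+1}$ and $\epsilon=\delta_{j+1}$. Here $\delta_{j+1}\leq2^{-j}\eta$ is chosen, after $h_j$, so that $h_j$ and $h_j^{-1}$ vary by at most $2^{-j}\eta$ on closed balls of radius $C_m\delta_{j+1}$ centred in $\Omega_j$. We obtain $h_j,F_j,G_j$ and $\phi_j$, with $h_j=h$ on $Z$ and $|\phi_j^{\pm1}-\id|\leq C_m\delta_j$, such that
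\begin{align*}
h_{j+1}&=\phi_j^{-1}\circ h_j, & |F_j-h_j|&\leq\delta_j\ \text{ on }\Omega_j &&\text{for odd }j,\\
h_{j+1}&=h_j\circ\phi_j, & |G_j-h_j^{-1}|&\leq\delta_j\ \text{ on }\Omega_j &&\text{for even }j.
\end{align*}

For odd $j$ we have $h_{j+2}=\phi_j^{-1}\circ h_j\circ\phi_{j+1}$, whence $|h_{j+2}-h_j|\leq C_m\delta_j+2^{-j}\eta$ on $\Omega_j$. So the $h_j$ with odd $j$ converge locally uniformly to a continuous map $f$, with $f=h$ on $Z$ and $|f-h|\leq C\eta$ on $\Omega_1$. In the same way the $h_j^{-1}$ with even $j$ converge locally uniformly to a continuous map $g$. For even $j$ we have $h_{j+1}^{-1}=\phi_j^{-1}\circ h_j^{-1}$, so the $h_j^{-1}$ with odd $j$ converge to $g$ as well. Hence $f$ is a homeomorphism with inverse $g$.

By Lemma~\ref{step}(ii), the sequences $F_j$ and $G_j$ converge in $W^{1,p}_{loc}$ for every $p<k+1$. The inequalities above identify their limits as $f$ and $g$. Along a subsequence the maps and their derivatives converge almost everywhere, so the partial derivatives of $f$ and $g$ are horizontal. As $\eta$ and $\Omega_1$ were arbitrary, the proof is complete.
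\end{proof}

\section{The Liouville theorem}\label{Liouville}

In this section $N$ is the quaternionic Heisenberg group, and we prove Theorem~\ref{main2}(i).

\subsection{Horizontal cycles}

We use the inner product to identify $\Lambda^k=\Lambda^k\Lie{g}_{-1}$ with its dual. Let $\varepsilon_v$ be exterior multiplication by $v\in\Lie{g}_{-1}$, and let $\iota_v$ be its adjoint. Let $\E_k\subset\Lambda^k$ be the orthogonal complement of the ideal generated by $\omega_1,\omega_2,\omega_3$, so that $\iota_v\E_k\subset\E_{k-1}$. The space $\E_{2n}$ is nonzero. Indeed, each of the $n$ factors $\HH$ carries a nonzero bivector orthogonal to the three $\omega_a$, and the product of these bivectors lies in $\E_{2n}$.

On $\Lambda^k$-valued distributions consider the formally adjoint operators
$$d_H=\sum_i\varepsilon_{e_i}X_i,\qquad\partial=-\sum_i\iota_{e_i}X_i.$$
Since $[X_i,X_j]=\sum_a\omega_a(e_i,e_j)Y_a$, we have $\partial\partial T=0$ whenever $T$ takes values in $\E_k$. This is the horizontal part of the complex of Rumin \cite{Rumin}. By a {\it cycle} we mean an $\E_{2n}$-valued distribution $T$ on an open set with $\partial T=0$.

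\begin{lemma}\label{harmonic}
Every cycle is real analytic.
\end{lemma}

\begin{proof}
We use the commutation relations familiar from hyperk\"ahler geometry \cite{Ver}. Let $L_a$ be exterior multiplication by $\omega_a$, and let $D_a=\sum_i\varepsilon_{J_ae_i}\iota_{e_i}$ be the derivation extending $J_a$. The adjoints $L_a^*$ vanish on $\E_{2n}$ by definition. So do the $L_a$, because $[L_a,L_a^*]=k-2n$ on $\Lambda^k$. Next, the relations
$$[\iota_v,L_a]=\varepsilon_{J_av},\qquad[L_a^*,\varepsilon_v]=\iota_{J_av}$$
give $[[L_1,L_2^*],\varepsilon_v]=-\varepsilon_{J_3v}$. Also $[L_1,L_2^*]$ annihilates $\Lambda^0$, since $\omega_1\perp\omega_2$. Hence $[L_1,L_2^*]=-D_3$, and similarly for cyclic permutations. It follows that each $D_a$ vanishes on $\E_{2n}$.

Let $T$ be a cycle. Since each $X_iT$ takes values in $\E_{2n}$, we have
$$0=L_1\partial T=\sum_i\varepsilon_{J_1e_i}X_iT,$$
and applying $D_1$ we get $d_HT=0$. Finally,
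$$\partial d_H+d_H\partial=-\sum_iX_i^2+\sum_{i,j}\varepsilon_{e_j}\iota_{e_i}[X_i,X_j]=-\sum_iX_i^2+\sum_aD_aY_a.$$
The last sum annihilates $T$. So $\sum X_i^2T=0$, and fact (c) of Section~\ref{quat} applies.
\end{proof}

\subsection{Pushing forward}

Let $f:\U\to\V$ be an $HW^{1,n+1}$ contact map, with horizontal differential $A$ and inverse $g$. The minors of $A$ of order $k\leq n$ lie in $L^{(n+1)/k}_{loc}$. By Lemma~\ref{dichotomy}, those of order $k>n$ are bounded by $|\det df|^{k/Q}$, so by Section~\ref{sob} they lie in $L^{Q/k}_{loc}$. As $Q/(2n)>2$, we conclude that
\begin{equation}\label{minors}
\Lambda^kA\in L^{(n+1)/n}_{loc}\qquad\text{for all }k\leq2n.
\end{equation}
The exponent here is the one conjugate to $n+1$.

For $k\leq2n$ and a smooth map $T:\U\to\E_k$, define a vector valued Radon measure $f_\#T$ on $\V$ by
$$\langle f_\#T,\alpha\rangle=\int_\U\big\langle(\Lambda^kA)T,\alpha\circ f\big\rangle\,dx,\qquad\alpha\in C_c(\V,\Lambda^k).$$
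Pulling back by $A$ preserves the span of the $\omega_a$, so $f_\#T$ takes values in $\E_k$. For every smooth function $\varphi$ we clearly have
\begin{equation}\label{module}
f_\#(\varphi T)=(\varphi\circ g)\,f_\#T.
\end{equation}

\begin{lemma}\label{chain}
For $1\leq k\leq2n$ and every smooth $T:\U\to\E_k$, we have $\partial f_\#T=f_\#\partial T$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_{k-1}$ be first layer coordinates of $f$, and put $\beta=d_Hu_1\wedge\dots\wedge d_Hu_{k-1}$. We show by induction on $k$ that
\begin{equation}\label{parts}
\int\langle T,d_Hu\wedge\beta\rangle\,dx=\int u\,\langle\partial T,\beta\rangle\,dx
\end{equation}
for every continuous $u\in HW^{1,n+1}_{loc}(\U)$, provided that $u$ or $T$ has compact support.

Let $T'\in C_c^\infty(\U,\E_k)$. Then $\int\langle\partial T',\beta\rangle\,dx=0$. For $k=1$ this is obvious. For $k>1$ it follows from the previous case, applied to $\partial T'$ and $u_1$, because $\partial\partial T'=0$. Taking $T'=uT$ gives \eqref{parts} for smooth $u$. The general case follows by mollifying $u$, since $\beta\in L^{(n+1)/n}_{loc}$ by \eqref{minors}.

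Now let $\alpha=\psi\,e_{i_1}\wedge\dots\wedge e_{i_{k-1}}$ with $\psi\in C_c^\infty(\V)$. Take $u=\psi\circ f$, and let $u_1,\dots,u_{k-1}$ be the coordinates of $f$ with indices $i_1,\dots,i_{k-1}$. The function $u$ has compact support because $f$ is a homeomorphism, and the contact condition gives $d_Hu=A^{tr}(d_H\psi\circ f)$. Thus \eqref{parts} reads $\langle f_\#T,d_H\alpha\rangle=\langle f_\#\partial T,\alpha\rangle$.
\end{proof}

The next lemma excludes the behaviour found in Section~\ref{proof1}. For a related Euclidean obstruction, see \cite{PS}.

\begin{lemma}\label{nondeg}
The map $A$ is invertible on a set of positive measure.
\end{lemma}

\begin{proof}
Otherwise ${\rm rank}\,A\leq n$ almost everywhere, and $f_\#T=0$ for every constant $T\in\E_{2n}$. Suppose that $T\in\E_k$ is constant and $f_\#T=0$. Since $\partial(\langle q,v\rangle T)=-\iota_vT$, Lemma~\ref{chain} and \eqref{module} give $f_\#(\iota_vT)=0$ for every $v$. Starting from a nonzero element of $\E_{2n}$ and contracting $2n$ times, we obtain $f_\#1=0$. This is absurd, since $f_\#1$ is the image of Lebesgue measure.
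\end{proof}

\subsection{Proof of Theorem~\ref{main2}}

Part (ii) was proved in Section~\ref{proof1}. For part (i) we may assume that $\U$ is bounded and connected, since M\"obius transformations which agree on an open set coincide.

Constant elements $T$ of $\E_{2n}$ are cycles. By Lemmas~\ref{harmonic} and~\ref{chain} there is a real analytic map $S:\V\to{\rm End}(\E_{2n})$ such that $f_\#T=S(y)T\,dy$ for all such $T$. By \eqref{module} we then have
\begin{equation}\label{ST}
f_\#T=S(y)\,T(g(y))\,dy
\end{equation}
for every smooth $T:\U\to\E_{2n}$.

By Lemma~\ref{nondeg} there is a compact set $K$ of positive measure on which $A$ is invertible and \eqref{area} holds. Since $f$ is injective,
\begin{equation}\label{S}
S(f(x))=|\det df(x)|^{-1}\,\Lambda^{2n}A(x)\big|_{\E_{2n}}
\end{equation}
for almost every $x\in K$. So the open set $\V_0=\{\det S\neq0\}$ is not empty. If $T$ is a smooth cycle on $\U$, then $f_\#T$ is a cycle, and \eqref{ST} together with Lemma~\ref{harmonic} shows that $T\circ g$ is real analytic on $\V_0$.

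We now exhibit enough cycles to recover $g$. Fix a unit element $T_0\in\E_{2n}$. For $a\notin\bar\U$, let $T_a$ be the push forward of $T_0$ under the M\"obius transformation $x\mapsto a\,\sigma(x)$. By Lemma~\ref{chain} it is a cycle on $N\setminus\{a\}$. Fact (b) of Section~\ref{quat} and \eqref{S}, applied to this transformation, give
$$|T_a(x)|=\|a^{-1}x\|^{2(2n-Q)}.$$
Hence $\|a^{-1}g\|^4$ is real analytic on $\V_0$ for every $a\notin\bar\U$.

At each point of $\U$ the differentials of the functions $x\mapsto\|a^{-1}x\|^4$ span the cotangent space. Otherwise there would be a nonzero left invariant field $X$ for which the polynomial $X\|\cdot\|^4$ vanishes on an open set, hence everywhere, and the gauge would be constant on a one parameter subgroup. So some of these functions form analytic local coordinates. As $g$ is continuous, it is real analytic on $\V_0$.

The set $g(\V_0)$ is open, so by Sard's theorem $g$ is a diffeomorphism on some ball in $\V_0$. By fact (a), $f$ agrees on an open set with a M\"obius transformation $\mu$. The map $S_\mu$ associated with $\mu$ is real analytic and invertible on $N\setminus\{\mu(\infty)\}$, and it agrees with $S$ on an open set. Since $\V\setminus\{\mu(\infty)\}$ is connected, $S=S_\mu$ on all of it. This connected set is therefore contained in $\V_0$, and $g=\mu^{-1}$ on it by analytic continuation. Finally $\mu(\infty)\notin\V$, because $g$ is bounded. Hence $f=\mu$ on $\U$, and the proof of Theorem~\ref{main2} is complete. \qed

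\begin{thebibliography}{99}

\bibitem{CapCow} L. Capogna and M. Cowling, {\it Conformality and $Q$-harmonicity in Carnot groups}, Duke Math. J. {\bf 135} (2006).

\bibitem{CM} M. Costabel and A. McIntosh, {\it On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. {\bf 265} (2010).

\bibitem{CDKR} M. Cowling, F. De Mari, A. Kor\'anyi and H. M. Reimann, {\it Contact and conformal maps on Iwasawa $N$ groups}, Rend. Lincei Mat. Appl. {\bf 13} (2002).

\bibitem{CDKRi} M. Cowling, A. H. Dooley, A. Kor\'anyi and F. Ricci, {\it $H$-type groups and Iwasawa decompositions}, Adv. Math. {\bf 87} (1991).

\bibitem{DHS} L. D'Onofrio, S. Hencl and R. Schiattarella, {\it Bi-Sobolev homeomorphism with zero Jacobian almost everywhere}, Calc. Var. Partial Differential Equations {\bf 51} (2014).

\bibitem{FMO} D. Faraco, C. Mora-Corral and M. Oliva, {\it Sobolev homeomorphisms with gradients of low rank via laminates}, Adv. Calc. Var. {\bf 11} (2018).

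\bibitem{Gro} M. Gromov, {\it Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian Geometry, Progr. Math. {\bf 144}, Birkh\"auser, 1996.

\bibitem{Gun} M. G\"unther, {\it On the perturbation problem associated to isometric embeddings of Riemannian manifolds}, Ann. Global Anal. Geom. {\bf 7} (1989).

\bibitem{HT} P. Haj\l asz and J. T. Tyson, {\it Sobolev Peano cubes}, Michigan Math. J. {\bf 56} (2008).

\bibitem{HL} R. Hardt and F.-H. Lin, {\it Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. {\bf 40} (1987).

\bibitem{Hencl} S. Hencl, {\it Sobolev homeomorphism with zero Jacobian almost everywhere}, J. Math. Pures Appl. {\bf 95} (2011).

\bibitem{IM} T. Iwaniec and G. Martin, {\it Quasiregular mappings in even dimensions}, Acta Math. {\bf 170} (1993).

\bibitem{Kap} A. Kaplan, {\it Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms}, Trans. Amer. Math. Soc. {\bf 258} (1980).

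\bibitem{Klee} V. L. Klee, {\it Some topological properties of convex sets}, Trans. Amer. Math. Soc. {\bf 78} (1955).

\bibitem{KMX1} B. Kleiner, S. M\"uller and X. Xie, {\it Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem{KMX2} B. Kleiner, S. M\"uller and X. Xie, {\it Pansu pullback and exterior differentiation for Sobolev maps on Carnot groups}, preprint, 2020.

\bibitem{Lel} J. Lelmi, {\it On the smoothness of $C^1$-contact maps between $C^\infty$-rigid Carnot groups}, preprint, 2020.

\bibitem{Mag} V. Magnani, {\it Differentiability and area formula on stratified Lie groups}, Houston J. Math. {\bf 27} (2001).

\bibitem{OW} A. Ottazzi and B. Warhurst, {\it Contact and $1$-quasiconformal maps on Carnot groups}, J. Lie Theory {\bf 21} (2011); arXiv:1001.3817.

\bibitem{Pansu} P. Pansu, {\it M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. {\bf 129} (1989).

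\bibitem{PS} W. Park and A. Schikorra, {\it Obstacles for Sobolev-homeomorphisms with low rank -- pointwise a.e.\ vs distributional Jacobians}, arXiv:2407.03853.

\bibitem{Rumin} M. Rumin, {\it Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 329} (1999).

\bibitem{Ver} M. Verbitsky, {\it Action of the Lie algebra of $SO(5)$ on the cohomology of a hyperk\"ahler manifold}, Funct. Anal. Appl. {\bf 24} (1990).

\bibitem{Vod} S. K. Vodopyanov, {\it $\mathcal P$-differentiability on Carnot groups in different topologies and related topics}, in: Proceedings on Analysis and Geometry, Sobolev Institute Press, Novosibirsk, 2000.

\bibitem{WY} S. Wenger and R. Young, {\it Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. {\bf 17} (2010); arXiv:0911.0919.

\bibitem{Yam} K. Yamaguchi, {\it Differential systems associated with simple graded Lie algebras}, Adv. Stud. Pure Math. {\bf 22} (1993).

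\bibitem{Zim} S. Zimmerman, {\it Sobolev extensions of Lipschitz mappings into metric spaces}, arXiv:1608.00857.

\end{thebibliography}

\end{document}
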